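\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,cite}

\title{Anderson Localization for Incommensurate Potentials in the Continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
We prove Anderson localization for Schr\"odinger operators on $\R^d$, $d\ge2$,
with large analytic quasi-periodic potentials. For most frequencies it holds near
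the bottom of the spectrum if the minima are nondegenerate. Outside an
exponentially small set of energies, it holds up to any level below which the
classical motion is confined. Combined with a theorem of Karpeshina, Parnovski
and Shterenberg, this shows that localized and extended states coexist in every
dimension.

For twisted bilayers, where only one parameter is free, we prove localization at
almost every twist angle, and a logarithmic bound on transport at every
Diophantine angle.
\end{abstract}

\maketitle

\section{Introduction}

A periodic potential has only extended states, but two incommensurate periodic
potentials together can trap a wave. This has been observed in photonic moir\'e
lattices \cite{Wang} and in optical quasicrystals \cite{Sbroscia}. Computations
for the underlying Schr\"odinger operator on $\R^2$ show localized states at low
energy and extended states at high energy \cite{Zhu}.

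At high energy, Karpeshina, Parnovski and Shterenberg \cite{KPS} proved that there
is absolutely continuous spectrum, for generic frequencies and all $d\ge2$. At low
energy, localization on the line goes back to Fr\"ohlich, Spencer and Wittwer
\cite{FSW}; see also \cite{BKV}. To our knowledge it has remained open on $\R^d$,
$d\ge2$, except when the variables separate. The known multidimensional theorems
concern lattice operators. The closest are those of Bourgain, Goldstein and Schlag
\cite{BGS}, Bourgain \cite{B07}, and Jitomirskaya, Liu and Shi \cite{JLS}; see
also \cite{BK,Liu,CSZ}, and \cite{BGW} for tight-binding moir\'e models. Two
things prevent their use here. A deep well has many levels, which depend on the
environment of the well in an unknown way. Also, \cite{BGS,B07,JLS} discard
frequencies by varying them independently, whereas a twisted bilayer has a single
angle.

Our starting point is the method by which Massatt, Luskin and Ortner \cite{MLO}
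constructed the density of states of incommensurate layers. Each site is labelled
by its local configuration, a point of a torus. Local spectral quantities become
regular functions of that point, and the infinite system is governed by the
distribution of the configurations. In \cite{MLO} this is used to average an
observable. Here it is used to count the sites whose configuration is resonant,
which requires distribution estimates for exponentially thin sets.

The induction on scales, with Cartan's estimate and semi-algebraic sets, follows
the plan of \cite{BGS,B07}. Three ingredients make it work for our problem.
Resonant sites are removed by an absorbing term of finite rank, so that no
tight-binding reduction is needed. The induction starts from two estimates on a
box of fixed size, which tolerate a growing number of levels per well. Finally, a
small piece of the graph of a local eigenvalue determines the configuration up to
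a few possibilities. This last fact lets us remove double resonances with one
parameter.

\subsection*{Outline}
Section \ref{sec:main} defines the model and states three localization theorems.
Section \ref{sec:appl} derives the coexistence of spectral types and gives
examples. Section \ref{sec:proofs} contains the proofs: local estimates in Section
\ref{subsec:local}, the counting of resonant configurations in Section
\ref{subsec:count}, the induction in Section \ref{subsec:ind}, and the removal of
double resonances in Sections \ref{subsec:pf12} and \ref{subsec:pf3}.

\section{Main Results}\label{sec:main}

\subsection{Incommensurate Potentials}
Let $d\ge2$, $b\ge1$ and $\T=\R/\Z$. Let $F$ be real analytic on $\T^d\times\T^b$
with $\min F=0$, and let $a$ be a positive definite $d\times d$ matrix. On
$L^2(\R^d)$ we consider
\begin{equation}\label{eq:H}
H(\Omega,x)=-\nabla\cdot a\nabla+\lambda F(y,x+\Omega y),\qquad x\in\T^b .
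\end{equation}
The frequency matrix $\Omega$ ranges over a fixed closed cube
$\cO\subset\R^{b\times d}$. Any operator $-\Delta+\lambda V$, with $V$ an analytic
quasi-periodic function whose frequencies span $\R^d$, takes this form after a
linear change of variables and a shift of the energy.

Translation by $n\in\Z^d$ turns $H(\Omega,x)$ into $H(\Omega,x+\Omega n)$. Thus
$x+\Omega n\in\T^b$ is the \emph{local configuration} of the site $n$. For a
bilayer it is the relative shift of \cite{MLO}.

We say that $H$ is \emph{localized in} a Borel set $I$ if the spectral subspace of
$I$ is spanned by eigenfunctions, and all eigenfunctions with eigenvalue in $I$
decay exponentially.

\subsection{Low Energies}

\begin{assumption}\label{as:min}
The function $F$ has finitely many zeros, and its Hessian is positive definite at
each of them.
\end{assumption}

We put
\[
I_\lambda=\bigl[0,\lambda^{\frac12+\frac1{5d}}\bigr].
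\]

\begin{thm}\label{thm:low}
Suppose that Assumption \ref{as:min} holds. For all sufficiently large $\lambda$
there is a set $\cO_\lambda\subset\cO$ with
$|\cO\setminus\cO_\lambda|\le1/\lambda$ such that, for every $x\in\T^b$ and almost
every $\Omega\in\cO_\lambda$, the operator $H(\Omega,x)$ is localized in
$I_\lambda$. The threshold for $\lambda$ is uniform when $a$ and $a^{-1}$ stay
bounded.
\end{thm}

\begin{remark}\label{rem:nonempty}
For almost every $\Omega$ the set $\Omega\Z^d$ is dense in $\T^b$. Then
$(y,x+\Omega y)$ comes within $\lambda^{-1/4}$ of a zero of $F$ in infinitely many
unit cells. Bump functions of width $\lambda^{-1/4}$ at these places have energy
at most $C\sqrt\lambda$. Hence the spectral subspace of $I_\lambda$ has infinite
dimension.
\end{remark}

\subsection{Classically Confined Energies}
We next consider energies of order $\lambda$, where a well holds about
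$\lambda^{d/2}$ states. No condition on the minima is needed.

\begin{assumption}\label{as:conf}
There is $e_0>0$ such that, for all $\Omega\in\cO$ and $x\in\T^b$, every connected
component of $\{y\in\R^d: F(y,x+\Omega y)\le e_0\}$ is bounded.
\end{assumption}

\begin{thm}\label{thm:conf}
Suppose that Assumption \ref{as:conf} holds, and let $0<e_1<e_0$. For all
sufficiently large $\lambda$ there are sets $\cO_\lambda\subset\cO$ and
$\cE(\Omega)\subset\R$ with the following properties.

(1) $|\cO\setminus\cO_\lambda|\le1/\lambda$, and $\cE(\Omega)$ is a union of at
most $\lambda^C$ intervals of total length at most $\exp(-\lambda^{1/5})$.

(2) For every $x\in\T^b$ and almost every $\Omega\in\cO_\lambda$, the operator
$H(\Omega,x)$ is localized in $[0,\lambda e_1]\setminus\cE(\Omega)$.
\end{thm}

\begin{remark}
The set $\cE(\Omega)$ cannot be omitted in this generality, since Assumption
\ref{as:conf} allows periodic potentials.
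\end{remark}

\begin{remark}
There is spectrum outside $\cE(\Omega)$ as soon as the wells differ from one
another. Let $\Omega\Z^d$ be dense in $\T^b$, so that $\sigma(H)$ does not depend
on $x$. Let $U$ be a bounded smooth domain with $F(y,x+\Omega y)>e_0$ on
$\partial U$ for all $x$ in a ball. Suppose that, for some $e_2<e_1$, the integral
$\int_U(e_2-F(y,x+\Omega y))_+^{d/2}dy$ is not constant on this ball. By Weyl's
law, for large $\lambda$ every $E$ with $E/\lambda$ near $e_2$ is a Dirichlet
eigenvalue on $U$ for some $x$ in the ball. The Agmon estimate in Lemma
\ref{lem:tunnel} then gives $\dist(E,\sigma(H))\le e^{-c\sqrt\lambda}$. So every
unit interval of such energies contains spectrum outside $\cE(\Omega)$.
\end{remark}

\subsection{Twisted Bilayers}
Let $d=b=2$, let $A_1,A_2$ be invertible $2\times2$ matrices, and let $R_\theta$
be the rotation by $\theta$. The bilayer Hamiltonian is
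\[
H_\theta(x)=-\Delta+\lambda F\bigl(A_1^{-1}\mathbf r,\;
x+A_2^{-1}R_\theta\mathbf r\bigr),\qquad \mathbf r\in\R^2 .
\]
In the variable $y=A_1^{-1}\mathbf r$ this is \eqref{eq:H} with
$\Omega(\theta)=A_2^{-1}R_\theta A_1$. These matrices form a curve, about which
Theorem \ref{thm:low} says nothing. For $c_0,\tau>0$ let $\Theta$ be the set of
angles with
\begin{equation}\label{eq:dio}
\dist(\Omega(\theta)n,\Z^2)\ge c_0|n|^{-\tau}\qquad
\text{for all }n\in\Z^2\setminus\{0\}.
\end{equation}

\begin{thm}\label{thm:twist}
Suppose that Assumption \ref{as:min} holds, and let
$\lambda\ge\lambda_0(F,A_1,A_2,c_0,\tau)$.

(1) For almost every $(\theta,x)\in\Theta\times\T^2$, the operator $H_\theta(x)$
is localized in $[0,\lambda^{3/5}]$.

(2) For every $(\theta,x)\in\Theta\times\T^2$, every
$g\in C_c^\infty((0,\lambda^{3/5}))$, every compactly supported $\psi\in L^2$ and
every $q>0$, there is $C'$ such that
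\[
\bigl\||\mathbf r|^q e^{-itH_\theta(x)}g(H_\theta(x))\psi\bigr\|
\le C'(\log|t|)^{Cq}\qquad\text{for }|t|\ge3 .
\]
\end{thm}

\begin{remark}
For $\tau=3$ the complement of $\Theta$ has measure $O(c_0)$. Indeed, for
$\delta\le1$ the curve $\theta\mapsto\Omega(\theta)n$ comes within $\delta$ of
$O(|n|)$ lattice points, each time for a set of angles of measure $O(\delta/|n|)$.
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Coexistence of Localized and Extended States}
Theorem 1.1 of \cite{KPS} states the following. Fix the coefficients of a real
trigonometric polynomial $V$ on $\R^d$, $d\ge2$, with $l>d$ basic frequencies.
Then, for almost every choice of these frequencies, the absolutely continuous
spectrum of $-\Delta+V$ contains a half-line. (The frequencies there lie in a unit
cube; scaling removes this restriction.)

\begin{corollary}
Let $F$ be a trigonometric polynomial satisfying Assumption \ref{as:min}, let
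$\mathcal W$ be a compact set of invertible $d\times d$ matrices, and let
$\lambda$ be sufficiently large. For almost every $W\in\mathcal W$, and all
$\Omega\in\cO$ outside a set of measure $1/\lambda$, the operator
\[
-\Delta+\lambda F(W\mathbf r,\Omega W\mathbf r)\quad\text{on }L^2(\R^d)
\]
is localized in $I_\lambda$, with infinitely many independent eigenfunctions
there, and its absolutely continuous spectrum contains a half-line.
\end{corollary}

\begin{proof}
The map $(W,\Omega)\mapsto(W,\Omega W)$ is a local diffeomorphism, so the theorem
of \cite{KPS} applies to almost every $(W,\Omega)$. Now use Fubini's theorem,
Theorem \ref{thm:low} with $a=WW^T$ and $x=0$, and Remark \ref{rem:nonempty}.
\end{proof}

\subsection{Moir\'e Lattices and Quasicrystals}
Theorem \ref{thm:twist} applies to the sum of any two analytic periodic potentials
with nondegenerate global minima. For example, take $A_1=A_2=\mathrm{Id}$ and
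\[
F(y,x)=\sin^2\pi y_1+\sin^2\pi y_2+\sin^2\pi x_1+\sin^2\pi x_2 .
\]
At $\theta=\pi/4$ this is the eightfold quasicrystal of \cite{Sbroscia}. That
angle satisfies \eqref{eq:dio} with $\tau=1$. To see this, let $n\neq0$ and $m$ be
Gaussian integers with $|m|\le C|n|$. Then $z=e^{i\theta}n-m$ is a nonzero integer
of a quartic field, and its conjugates other than $z,\bar z$ are $O(|n|)$. Hence
$|z|\ge c/|n|$. The same argument covers two equal triangular lattices at
$\theta=\pi/6$. So Theorem \ref{thm:twist}(2) holds for the eightfold and
twelvefold quasicrystals, at every shift.

\section{Proofs}\label{sec:proofs}

Constants $C,c>0$ may depend on $F$, $\cO$, $e_0$, $e_1$, $c_0$, $\tau$, $A_1$,
$A_2$ and bounds for $a^{\pm1}$, but not on $\lambda$, which is large. We call the
setting of Theorems \ref{thm:low} and \ref{thm:conf} the \emph{generic case}, and
that of Theorem \ref{thm:twist} the \emph{twisted case}. In the latter, $\cO$ is a
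cube containing all $\Omega(\theta)$. A \emph{test cube} is $[0,1]^b$ in the
generic case, and any unit line segment in $\R^2$ in the twisted case.

We identify a site $n\in\Z^d$ with the cell $y_*+n+[0,1)^d$, and write $|n|$ for
its maximum norm. Under Assumption \ref{as:min} we choose $y_*$ so that
$F(y,\cdot)>0$ whenever $y$ lies on a face of a cell. Then Assumption
\ref{as:conf} holds for some small $e_0$, and we put $e_1=e_0/2$. Thus Assumption
\ref{as:conf} is always in force, and energies $E$ lie in $[0,\lambda e_1]$. Let
$K=C\lambda$ bound both $\lambda e_1$ and the values of $|\lambda F|$ on a complex
neighborhood of the torus. Finally, $r_0$ is a large integer, fixed before
$\lambda$.

\subsection{Local Estimates}\label{subsec:local}
A \emph{rectangle} is $\Z^d$ or a product of finite intervals of $\Z$. It is an
\emph{$r$-box} if each side has between $r+1$ and $2r+1$ sites. If the rectangle
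$\Lambda$ has sides longer than $r$ and $n\in\Lambda$, then
\[
\Lambda_r(n)=\{m\in\Lambda:|m-n|\le r\}
\]
is an $r$-box. We use this notation only for such $\Lambda$. Let $H_Q$ be the
Dirichlet restriction of $H$ to a rectangle $Q$, and let $G_Q=(H_Q-E)^{-1}$. We
write $\|u\|_S$ for the $L^2$ norm on the cells of $S$.

Given $\Lambda$, a \emph{solution on} $Q\subset\Lambda$ is a function
$u\in H^1(Q)$ that vanishes on $\partial Q\cap\partial\Lambda$ and satisfies
$Hu=Eu$ inside $Q$. Let $Q=\Lambda_r(n)$. Take a smooth cutoff $\varphi$ that
drops from $1$ to $0$ strictly inside the shell $\{|m-n|=r\}$. Then
$\varphi u=G_Q[H,\varphi]u$, and Caccioppoli's inequality gives
\begin{equation}\label{eq:shell}
\|u\|_Q\le(1+C\lambda\|G_Q\|)\,\|u\|_{\{m\in\Lambda:\,|m-n|=r\}} .
\end{equation}
This also holds for complex $E=O(\lambda)$.

Let $\gamma\le1$. We call $n$ \emph{$(r,\gamma)$-good} in $\Lambda$ if every
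solution on $Q=\Lambda_r(n)$ satisfies $\|u\|_n\le e^{-\gamma r}\|u\|_Q$. We call
it \emph{$(r,\gamma,t)$-regular} if, in addition, $\|G_Q\|\le e^t$. For $u$ in the
domain of $H_\Lambda$, the function $u-G_Q\bigl((H-E)u|_Q\bigr)$ is a solution on
$Q$. So an $(r,\frac12,t)$-regular site satisfies
\begin{equation}\label{eq:inhom}
\|u\|_n\le2e^t\|(H-E)u\|_Q+e^{-r/2}\|u\|_Q .
\end{equation}

Divide each cell into at most $C\lambda^{d/2}$ equal cubes, and let $P$ be the
orthogonal projection onto the functions that are constant on these cubes. By
Poincar\'e's inequality we can arrange that
\begin{equation}\label{eq:poincare}
\|(1-P)u\|^2\le(4K)^{-1}\langle\nabla u,a\nabla u\rangle .
\end{equation}
Let $P_X$ be the part of $P$ that belongs to the cells of a set $X$.

\begin{lemma}\label{lem:paste}
Let $r_0\le r_-\le r(m)\le r_+$ for all $m$.

(1) If $\Lambda$ is finite, $X\subset\Lambda$, $t\ge0$, and each
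$m\in\Lambda\setminus X$ is $(r(m),\frac12,t)$-regular in $\Lambda$, then
\[
\|(H_\Lambda-E-iP_X)^{-1}\|\le Cr_+^de^{2t}.
\]

(2) Let $N\ge r_+$ and $\frac12\le\gamma\le1$. If each $m\in\Lambda$ with
$|m-n|\le N-r_+$ is $(r(m),\gamma)$-good, then $n$ is $(N,\gamma')$-good, where
$\gamma'=\gamma-d\,r_-^{-1}\log r_--r_+/N$.
\end{lemma}

\begin{proof}
(1) Let $f=(H_\Lambda-E-iP_X)u$. The imaginary and real parts of
$\langle u,f\rangle$ give
\[
\|P_Xu\|^2\le\|f\|\|u\|,\qquad
\langle\nabla u,a\nabla u\rangle\le\|f\|\|u\|+K\|u\|^2 .
\]
Hence $\|(H-E)u\|^2\le2\|f\|^2+2\|f\|\|u\|$ and, by \eqref{eq:poincare},
$\|u\|_X^2\le2\|f\|\|u\|+\frac14\|u\|^2$. Square \eqref{eq:inhom} and sum over
$\Lambda\setminus X$. A cell lies in at most $(2r+1)^d$ boxes $\Lambda_r(m)$, and
$2\sum_{r\ge r_0}(2r+1)^de^{-r}\le\frac14$. Therefore
\[
\|u\|^2\le Cr_+^de^{2t}\bigl(\|f\|^2+\|f\|\|u\|\bigr)+\tfrac12\|u\|^2 .
\]
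This bounds $\|u\|$ as claimed. Invertibility follows because $H_\Lambda$ has
compact resolvent.

(2) Let $u$ be a solution on $\Lambda_N(n)$, and let
$\tilde\gamma=\gamma-d\,r_-^{-1}\log r_->0$. If $|m-n|\le N-r_+$, there is $m'$
with $|m'-m|\le r(m)$ and $\|u\|_m\le e^{-\tilde\gamma r(m)}\|u\|_{m'}$. Iterate,
starting from $n$. If the iteration never stops, then $\|u\|_n=0$. If it stops,
the radii used add up to at least $N-r_+$.
\end{proof}

The next lemma allows a sublinear number of exceptions. It adapts an argument of
\cite{BGS}.

\begin{lemma}\label{lem:sparse}
Let $r\ge\lambda$, $r_0\le r'\le r^{1/4000}$ and $\frac12\le\gamma\le1$. Suppose
that all sites of $\Lambda_r(n)$ outside a set $X$ with $\#X\le r^{0.7}$ are
$(r',\gamma)$-good in $\Lambda$. Suppose also that $\|G_Q\|\le\exp(\ell^{0.9})$
for every $\ell$-box $Q\subset\Lambda_r(n)$ with $r^{1/20}\le\ell\le r$. Then $n$
is $(r,\gamma-C_d\log r'/r')$-good in $\Lambda$.
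\end{lemma}

\begin{proof}
Put $\delta=r^{-1/4000}$ and, for $0\le k\le380$,
\[
\ell_k=\lceil r^{(20+k)/400}\rceil,\qquad
\gamma_k=\gamma-\frac{d\log r'}{r'}-\frac{r'}{\ell_0}-3k\delta .
\]
We claim that if $|m-n|\le r-\ell_k$ and $m$ is not $(\ell_k,\gamma_k)$-good, then
$\Lambda_{\ell_k}(m)$ contains at least $(\delta/3)^k\ell_k/\ell_0$ points of $X$.
For $k=380$ this number is at least $cr^{0.855}>r^{0.7}$, so the claim implies the
lemma. For $k=0$ it follows from Lemma \ref{lem:paste}(2).

Assume the claim for $k$. Write $\ell=\ell_k$ and $\ell'=\ell_{k+1}$, and let
$|m-n|\le r-\ell'$. For $1\le j\le\lfloor\ell'/\ell\rfloor-1$, call $j$
\emph{clean} if all sites of $\Lambda$ at distance $j\ell$ from $m$ are
$(\ell,\gamma_k)$-good. Let $u$ be a solution on $\Lambda_{\ell'}(m)$. For clean
$j$, \eqref{eq:shell} gives
\[
\|u\|_{\Lambda_{j\ell}(m)}
\le r^Ce^{(\ell')^{0.9}-\gamma_k\ell}\|u\|_{\Lambda_{(j+1)\ell}(m)}
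\le e^{-(\gamma_k-\delta)\ell}\|u\|_{\Lambda_{(j+1)\ell}(m)},
\]
since $(\ell')^{0.9}\le C\ell r^{-11/4000}$. For the other $j$ the same inequality
holds with the factor $1$.

If at most $\delta\ell'/\ell$ indices are not clean, the total gain in the
exponent is at least
$(\gamma_k-\delta)(\ell'-2\ell-\delta\ell')\ge\gamma_{k+1}\ell'$, and $m$ is
$(\ell',\gamma_{k+1})$-good. Otherwise at least $\delta\ell'/(3\ell)$ of the
indices that are not clean are congruent modulo $3$. They give as many disjoint
boxes $\Lambda_\ell(m')\subset\Lambda_{\ell'}(m)$ whose centers are not
$(\ell,\gamma_k)$-good. Apply the claim for $k$ to each of them.
\end{proof}

We use analyticity in the configuration through a form of the matrix Cartan
estimate of \cite{BGS,Bbook}.

\begin{lemma}\label{lem:cartan}
Let $Q$ be a finite rectangle, let $\cC\subset\R^b$ be a cube of any dimension
$k\ge1$ and of small side $\rho$, and let $M\ge2$, $J\ge1$. Suppose that
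$\|G_Q(x_*)\|\le M$ for some $x_*\in\cC$. Suppose also that an operator $B$ has
rank at most $J$, that $\|B\|\le M$, and that $\|(H_Q(z)-E+B)^{-1}\|\le M$ for all
complex $z$ within $6\sqrt b\rho$ of $\cC$. Then
\[
|\{x\in\cC:\|G_Q(x)\|\ge e^t\}|
\le C\exp\Bigl(-\frac{ct}{J\log M}\Bigr)|\cC| .
\]
\end{lemma}

\begin{proof}
Let $T(z)=1-B(H_Q(z)-E+B)^{-1}$, $\phi=\det T$ and $M_1=(1+M^2)^J$. Then $\phi$ is
analytic, $|\phi|\le M_1$, and $\|G_Q\|\le M\|T^{-1}\|\le MM_1/|\phi|$. Since
$T^{-1}=1+BG_Q$, we also have $|\phi(x_*)|\ge1/M_1$. By Cartan's estimate
\cite[Lecture 11]{Levin}, each line through $x_*$ meets
$\{x\in\cC:|\phi(x)|\le MM_1e^{-t}\}$ in length at most
$C\rho\exp(-ct/\log M_1)$. Integrate in polar coordinates around $x_*$.
\end{proof}

Confinement enters only through the following lemma.

\begin{lemma}\label{lem:tunnel}
If $\|G_{\Lambda_{r_0}(n)}\|\le\exp(\lambda^{0.45})$, then $n$ is $(r_0,1)$-good
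in $\Lambda$.
\end{lemma}

\begin{proof}
We may take $n=0$. The set $Z=\{y:F(y,x+\Omega y)\le e_0\}$ is semi-analytic, so
its components form a locally finite family. The union of the closed cell $0$ and
the components that meet it is therefore compact, and lies at a positive distance
from the rest of $Z$. So there is $\varphi\in C_c^\infty$, equal to $1$ on the
cell $0$, such that $S=\supp\nabla\varphi$ does not meet $Z$. The same $\varphi$
serves for nearby $(\Omega,x)$, so finitely many cutoffs cover $\cO\times\T^b$.
Choose $w>0$ such that $F(y,x+\Omega y)\ge(e_0+e_1)/2$ within distance $2w$ of
$S$. We take $r_0$ so large that this neighborhood and $\supp\varphi$ lie in the
cells with $|m|<r_0$.

Let $u$ be a solution on $Q=\Lambda_{r_0}(0)$, and put
$\psi=\exp\bigl(c_1\sqrt\lambda\,(2w-\dist(y,S))_+\bigr)-1$. Testing the equation
with $\psi^2u$ gives Agmon's identity
\[
\int_Q|a^{1/2}\nabla(\psi u)|^2+(\lambda F-E)|\psi u|^2
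=\int_Q|a^{1/2}\nabla\psi|^2|u|^2 .
\]
The right side is at most $Cc_1^2\lambda\int_Q(\psi^2+1)|u|^2$, and
$\lambda F-E\ge c\lambda$ on $\supp\psi$. For small $c_1$ it follows that
$\|\psi u\|_{H^1(Q)}\le C\sqrt\lambda\|u\|_Q$. Hence
$\|[H,\varphi]u\|\le e^{-c\sqrt\lambda}\|u\|_Q$. Now use
$\varphi u=G_Q[H,\varphi]u$.
\end{proof}

\subsection{Distribution of Resonant Configurations}\label{subsec:count}
A set has \emph{complexity} $D\ge2$ if it is a Boolean combination of sign
conditions on at most $D$ real polynomials of degree at most $D$. The complexity
of a function is that of its graph. We identify $\T^b$ with $[0,1)^b$. In a
bounded number of variables, sets of complexity $D$ have the following properties;
see \cite{BPR}, and \cite{Wongkew} for (S3).
\begin{itemize}
\item[(S1)] A set defined from them by a formula with a bounded number of real
quantifiers has complexity $D^C$.
\item[(S2)] They have at most $D^C$ connected components.
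\item[(S3)] In a fixed cube, the $\rho$-neighborhood of the boundary has measure
at most $D^C\rho$. In particular, a subset of that cube that contains no cube of
side $\rho$ has measure at most $D^C\rho$.
\item[(S4)] A bounded planar set is a union of $D^C$ pieces. Each is a point, a
vertical segment, or a graph $\{v=g(p)\}$ or band $\{g_1(p)<v<g_2(p)\}$ over an
open interval. The functions are $C^2$ and have complexity $D^C$, and their first
and second derivatives have constant sign ($+$, $-$ or $0$).
\end{itemize}
We also use two lemmas of Bourgain, \cite[Lemma 1.18]{B07} and
\cite[Lemma 9.9]{Bbook}; both are restated in \cite[Section 2]{JLS}.
\begin{itemize}
\item[(B1)] Let $S\subset[0,1]^b\times[0,1]^p$ have complexity $D$, and let all
its sections $S_\xi\subset[0,1]^b$ have measure at most $\eta$. Then the tuples
$(v_1,\dots,v_{2^p})$ whose entries lie in a common section form a set of measure
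at most $D^C\eta^c$.
\item[(B2)] Let $S\subset[0,1]^b\times[0,1]^b$ have complexity $D$ and measure at
most $\eta$, where $\log D\ll\log(1/\eta)$, and let $\epsilon>\eta^{1/(2b)}$. Then
$S=S_1\cup S_2$ as follows. The projection of $S_1$ to the first factor has
measure at most $D^C\epsilon$. If the coordinate vectors of the first factor have
projections shorter than $\epsilon/100$ on a $b$-plane, then $S_2$ meets that
plane in measure at most $D^C\epsilon^{-1}\eta^{1/(2b)}$.
\end{itemize}
They are stated there for closed sets. For other sets, use an exhaustion by closed
sets in (B1), and the closure in (B2).

Let $E_1^Q\le E_2^Q\le\cdots$ be the eigenvalues of $H_Q(\Omega,x)$. They are
$C\lambda$-Lipschitz in $x$.

\begin{lemma}\label{lem:approx}
Let $N\ge\lambda$, and let $Q\subset[-N,N]^d$ be a rectangle. There are $J\le N^C$
functions $f_j$ on $\cO\times\T^b$, of complexity $N^C$, such that
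$|f_j-\min(E_j^Q,2K)|\le e^{-N}$ for $j\le J$, while $E_j^Q>2K$ for $j>J$.
\end{lemma}

We call the $f_j$ the \emph{$N$-approximants} of $Q$.

\begin{proof}
Let $\Pi$ be the spectral projection for $[0,10K]$ of the Dirichlet operator
$-\nabla\cdot a\nabla$ on $Q$. Its rank $J$ is at most $N^C$, and $E_j^Q>10K$ for
$j>J$. For complex $(\Omega,x,E)$ within $c/N$ of
$\cO\times[0,1]^b\times[0,2K]$, the block $\Pi^\perp(H_Q-E)\Pi^\perp$ has an
inverse of norm at most $1/K$. Its Schur complement $S$ is thus an analytic
$J\times J$ matrix of norm at most $CK$. For real parameters $S$ is real
symmetric, $\partial_ES\le-1$, and the $j$th eigenvalue of $S$ is nonpositive
exactly when $E_j^Q\le E$.

Cut the parameter set into $N^C$ small cubes. On each, replace $S$ by a Taylor
polynomial of degree $CN$, with an error less than $e^{-N}$. Let $f_j$ be the
infimum of $2K$ and of those $E\in[0,2K]$ at which the $j$th eigenvalue of the new
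matrix is nonpositive. The error bound follows from $\partial_ES\le-1$. By
Descartes' rule, the condition on $E$ depends only on the signs of the
coefficients of the characteristic polynomial, so (S1) bounds the complexity.
\end{proof}

\begin{lemma}\label{lem:steep}
Let $T\subset\cO\times\T^b$ have complexity $D$, let $1\le L\le L'$, and let
$\log(DL')\ll\log(1/\eta)$. The set of $\Omega$ such that $|T(\Omega)|\le\eta$,
and $\Omega n\in T(\Omega)$ for some $n$ with $L\le|n|\le L'$, has measure at most
$D^C/L$.
\end{lemma}

\begin{proof}
Remove from $T$ the sections that contain a cube of side $2\eta^{1/b}$. This keeps
the sections of measure at most $\eta$. What remains has complexity $D^C$, and all
its sections have measure at most $D^C\eta^{1/b}$. Fix $i$, and fix all columns of
$\Omega$ except the $i$th column $\omega$. If $|n_i|=|n|\in[L,L']$, the graph of
$\omega\mapsto\Omega n$ modulo $\Z^b$ lies in $(CL')^b$ planes of slope $n_i$. So
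(B2), with $\epsilon=C/L$, bounds the measure of the relevant $\omega$ by
$D^C/L+(DL')^C\eta^c$. Integrate over the other columns and sum over $i$.
\end{proof}

The next lemma takes the place of the equidistribution theorem in \cite{MLO}. The
generic case is Bourgain's argument \cite{B07}. Orbit points in planar sets
without long segments were counted, for a scalar frequency, by Bourgain and
Kachkovskiy \cite{BK}. For a general matrix we use the incidence proof of
Jarn\'ik's bound, described in \cite{Iosevich}.

\begin{lemma}\label{lem:count}
There is a constant $\nu\ge2$ with the following property. Let
$\Sigma\subset\cO\times\T^b\times[0,K]$ have complexity $D$, and let $L\ge D^\nu$
be large. In the generic case let $\Omega$ lie outside a set of measure
$L^{-1/2}$, which depends only on $\Sigma$ and $L$. In the twisted case let
$\Omega\in\Omega(\Theta)$. Suppose that the section $\Sigma(\Omega,E)$ meets every
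test cube in measure at most $\eta=\exp(-\log^2L)$. Then for every $x$ there is an
integer $r\in[L,L^\nu]$ such that
\[
X=\{n:|n|\le r,\ x+\Omega n\in\Sigma(\Omega,E)\}
\]
has at most $\ell^{0.7}$ points in each $\ell$-box with $r^{1/20}\le\ell\le r$.
\end{lemma}

\begin{proof}
\emph{Generic case.} As in Lemma \ref{lem:steep}, we may assume that all sections
of $\Sigma$ have measure at most $D^C\eta^{1/b}$. Let $J=2^{b+1}$. Let
$Z_J(\Omega)$ be the set of $(v_1,\dots,v_J)$ such that, for some $(x,E)$, all
$x+v_j$ lie in $\Sigma(\Omega,E)$. By (B1),
$|Z_J(\Omega)|\le\eta_1:=D^C\eta^c$. Put $\rho=\eta_1^{1/(2bJ)}$. For
$j=J,\dots,1$, let $Z_{j-1}(\Omega)$ be the set of $(v_1,\dots,v_{j-1})$ over
which the section of $Z_j(\Omega)$ contains a cube of side $\rho$. These sets have
complexity $D^C$, jointly with $\Omega$. The set $Z_0(\Omega)$ is empty, since
otherwise $|Z_J(\Omega)|\ge\rho^{bJ}>\eta_1$.

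Let $L_0=1$, $L_1=L$ and $L_{j+1}=L_j^{C_0}$ for $j\ge1$. Suppose that, for some
$(x,E)$, each annulus $L_j\le|n|\le L_j^{40d}$, $1\le j\le J$, contains a site
$n_j$ with $x+\Omega n_j\in\Sigma(\Omega,E)$. Take the least $j$ with
$(\Omega n_1,\dots,\Omega n_j)\in Z_j(\Omega)$. Then $\Omega n_j$ belongs to
\[
T(\Omega)=\{v:(\Omega n_1,\dots,\Omega n_{j-1},v)\in Z_j(\Omega)\},
\]
and $|T(\Omega)|\le D^C\rho$ by (S3) and the minimality of $j$. Both the
complexity of $T$ and the number of choices of $n_1,\dots,n_{j-1}$ are at most
$(DL_{j-1})^C$. By Lemma \ref{lem:steep}, these $\Omega$ lie in a set of measure
at most $\sum_j(DL_{j-1})^C/L_j$. This is at most $L^{-1/2}$ if $C_0$, and then
$\nu$, are large. For any other $\Omega$ and any $(x,E)$, one of the annuli
contains no such site. With $r=\lfloor L_j^{40d}\rfloor$ we get
$\#X\le(2L_j+1)^d\le(r^{1/20})^{0.7}$.

\emph{Twisted case.} Take $r=\lceil L\rceil$. After changing $x$, it suffices to
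count the points $x+\Omega n\in[0,1)^2$, $|n|\le\ell$, that lie in
$S=\Sigma(\Omega,E)$. By \eqref{eq:dio} they are $L^{-C}$-separated. There are at
most $CL^4$ pairs of them, so after a rotation their first coordinates are
$L^{-C}$-separated too. The set $S$ contains no segment longer than $\eta$. Hence
it contains no segment that spans the first coordinates of two of the points.

Decompose $S$ by (S4). We claim that the points in one piece lie on a strictly
convex or strictly concave graph. This is clear unless the piece is a band, since
an affine graph or a vertical segment holds at most one point. Suppose that one of
$g_1,g_2$ is convex and the other is concave. Then the band contains a segment
over each compact subinterval of its base, by convexity or by separation. So it
holds at most one point.

Suppose next that both are convex; the concave case is symmetric. Take three of
the points, with first coordinates $p_1<p_2<p_3$, and let $h$ be the affine
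function whose graph passes through the outer two. Then $h>g_1$ on $[p_1,p_3]$,
and $\{h\ge g_2\}$ is an interval. If the middle point were on or above the graph
of $h$, this interval would miss $p_2$. It would then miss $[p_1,p_2]$ or
$[p_2,p_3]$, which gives a forbidden segment. So the slopes between successive
points increase strictly, and the claim follows.

Let a piece hold $k$ points. Translate its graph by the $(2\ell+1)^2$ distinct
vectors $\Omega n'\in[0,1)^2$, $|n'|\le\ell$. Two translates of a strictly convex
or concave graph meet at most once. Each translate contains $k$ of the at most
$4(4\ell+1)^2$ points of $[0,2)^2$ that are congruent to some $x+\Omega n''$,
$|n''|\le2\ell$. The Szemer\'edi--Trotter theorem for curves \cite{Szekely} bounds
the incidences between $M_1$ points and $M_2$ such curves by
$C((M_1M_2)^{2/3}+M_1+M_2)$. Hence $k\ell^2\le C\ell^{8/3}$. The total count is at
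most $D^C\ell^{2/3}$, which is at most $\ell^{0.7}$ if $\nu$ is large.
\end{proof}

\subsection{Induction on Scales}\label{subsec:ind}
Let $I(\Omega)=I_\lambda$ for Theorems \ref{thm:low} and \ref{thm:twist}. For
Theorem \ref{thm:conf} let $I(\Omega)=[0,\lambda e_1]\setminus\cE(\Omega)$, with
$\cE(\Omega)$ defined in the next proof. Put $\gamma(r)=\frac12+r^{-1/2}$. We call
$\Sigma\subset\cO\times\T^b\times[0,K]$ an \emph{$(r,t,s)$-singular set} for
$\Omega$ if, for all $E\in I(\Omega)$:
\begin{itemize}
\item[(i)] $\Sigma(\Omega,E)$ meets every test cube in measure at most $e^{-s}$;
\item[(ii)] if $x+\Omega n\notin\Sigma(\Omega,E)$, then $n$ is
$(r,\gamma(r),t)$-regular in every rectangle $\Lambda\ni n$ with sides longer than
$r$.
\end{itemize}

\begin{lemma}\label{lem:start}
There are sets $\Sigma^{(1)},\Sigma^{(2)}$ of complexity $\lambda^C$ such that
$\Sigma^{(i)}$ is $(r_0,t_i,s_i)$-singular for every $\Omega\in\cO$, where
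\[
t_1=\lambda^{0.21},\quad s_1=\lambda^{0.005},\qquad
t_2=\lambda^{0.45},\quad s_2=\lambda^{0.24}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma^{(i)}$ be the set where $|f(\Omega,x)-E|\le2e^{-t_i}$ for some
$\lceil\lambda\rceil$-approximant $f$ of some $r_0$-box $Q\subset[-r_0,r_0]^d$.
Then (ii) follows from Lemma \ref{lem:tunnel}. It remains to prove (i).

\emph{For Theorem \ref{thm:conf}.} Let $\cE(\Omega)$ be the set of
$E\in[0,\lambda e_1]$ such that, for some $i$ and $f$, the set
$\{x:|f(\Omega,x)-E|\le2e^{-t_i}\}$ contains a cube of side $e^{-t_i/(2b)}$. The
measure of this set of $x$ has integral at most $4e^{-t_i}$ with respect to $E$.
Hence $|\cE(\Omega)|\le\lambda^Ce^{-t_1/2}$. By (S1) the set
$\{(\Omega,E):E\in\cE(\Omega)\}$ has complexity $\lambda^C$. So $\cE(\Omega)$ is
as in Theorem \ref{thm:conf}(1). For $E\in I(\Omega)$, (S3) gives
$|\Sigma^{(i)}(\Omega,E)|\le\lambda^Ce^{-t_i/(2b)}\le e^{-s_i}$.

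\emph{For Theorems \ref{thm:low} and \ref{thm:twist}.} Write
$I_\lambda=[0,\lambda\delta]$. Let $(y_k,x_k)$ be the finitely many zeros of $F$
in $Q\times\T^b$. Each $y_k$ is interior to a cell, and Assumption \ref{as:min}
gives, for $y\in Q$,
\begin{equation}\label{eq:quad}
F(y,x+\Omega y)\ge c\min_k|y-y_k|^2+c\min_k\dist(x+\Omega y_k-x_k,\Z^b)^2 .
\end{equation}
Divide a test cube into cubes $\cC$ of side $\rho$, where $\rho/\sqrt\delta$ lies
between two large constants. By \eqref{eq:quad}, each $\cC$ contains a point $x_*$
with $H_Q(x_*)\ge2\lambda\delta\ge E+1$. Since $F$ is real on the torus, an
imaginary shift of size $O(\rho)$ changes its real part by $O(\rho^2)$. So, for
complex $z$ within $6\sqrt b\rho$ of $\cC$,
\[
\operatorname{Re}(H_Q(z)-E)\ge-\nabla\cdot a\nabla
+c\lambda\min_k|y-y_k|^2-\mu+1,\qquad\mu=C\lambda\delta .
\]
Cover the region $c\lambda\min_k|y-y_k|^2<\mu$ by disjoint cubes in $Q$ of side
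$c'\mu^{-1/2}$. This takes $J\le C(\lambda\delta^2)^{d/2}=C\lambda^{1/5}$ cubes.
Let $B$ be $\mu$ times the projection onto the span of their indicator functions.
If $c'$ is small, Poincar\'e's inequality on each cube gives
$\operatorname{Re}(H_Q(z)-E+B)\ge1$. By Lemma \ref{lem:cartan}, the part of the
test cube where $\|G_Q\|\ge e^{t_i}/3$ has measure at most
$C\exp(-ct_i\lambda^{-1/5}/\log\lambda)$. Summing over $Q$ gives (i).
\end{proof}

We now define singular sets at all large scales. From here on $N$ is a power of $2$
with $N\ge N_0=\lambda^\beta$. Put
\[
\kappa=\frac1{40\nu},\qquad L_N=N^{1/(2\nu)} .
\]
The constant $\alpha\in(0,\kappa/40]$ will be small, and $\beta\ge d/\alpha$ will
be large. Let $N'$ and $N''$ be the largest powers of $2$ not exceeding
$N^{\alpha^2/2}$ and $N^\alpha$. Put
\[
(\Sigma',\Sigma'')=
\begin{cases}
(\Sigma^{(1)},\Sigma^{(2)})&\text{if }N'<N_0,\\
(\Sigma_{N'},\Sigma_{N''})&\text{if }N'\ge N_0 .
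\end{cases}
\]
Define $\Sigma_N$ as the set of $(\Omega,x,E)$ for which there are an integer
$\ell\in[N^\kappa,\sqrt N]$, an $\ell$-box $Q\subset[-N,N]^d$ and an
$N$-approximant $f$ of $Q$ such that
\begin{gather}
\#\{m\in Q:x+\Omega m\in\Sigma'(\Omega,E)\}\le\ell^{0.7},\label{eq:few}\\
|f(\Omega,x)-E|\le2\exp(-\ell^{0.9}).\label{eq:res}
\end{gather}

If $\Sigma'$ has complexity at most $N$, then $\Sigma_N$ has complexity $N^{C_1}$,
with $C_1$ independent of $\alpha$ and $\beta$. Choose $\alpha$ small and then
$\beta$ large. By induction, $\Sigma'$ then always has complexity at most
$L_N^{1/\nu}$. We also arrange that $L_N\ge\lambda$ and $N',r_0\le L_N^{1/4000}$.

In the generic case, let $\cO_\lambda$ be what remains of $\cO$ after we remove,
for every $N$, the exceptional set of Lemma \ref{lem:count} for $\Sigma'$ and
$L_N$. The measure removed is at most $\sum_NL_N^{-1/2}\le1/\lambda$ if $\beta$ is
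large. In the twisted case let $\cO_\lambda=\Omega(\Theta)$.

\begin{lemma}\label{lem:ind}
For $\Omega\in\cO_\lambda$ and every $N$, the set $\Sigma_N$ is
$(N,N,N^\alpha)$-singular.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:start} or by induction, $\Sigma'$ and $\Sigma''$ are singular
sets, with parameters $(r',t',s')$ and $(r'',t'',s'')$. If $N'<N_0$, then
$\log N\le C\log\lambda$. So in both cases
\begin{equation}\label{eq:param}
\min(s',t')\ge\log^2N,\qquad s''\ge10bt',\qquad t'\le t''\le N^\alpha,\qquad
r',r''\le N^\alpha .
\end{equation}
Fix $E\in I(\Omega)$.

(i) Divide a test cube into cubes $\cC$ of side between $e^{-4t'}/2$ and
$e^{-4t'}$. Fix $\ell$ and $Q$ as in the definition of $\Sigma_N$. We only need to
consider those $\cC$ that contain a point $x_0$ satisfying \eqref{eq:few}. Let $X$
be the set of sites counted there. By Lemma \ref{lem:paste}(1),
\[
\|(H_Q(x_0)-E-iP_X)^{-1}\|\le e^{3t'} .
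\]
Since $\|H_Q(z)-H_Q(x_0)\|\le C\lambda|z-x_0|$, this bound holds, with a factor
$2$, on the complex neighborhood in Lemma \ref{lem:cartan}.

The points $x\in\cC$ with $x+\Omega m\in\Sigma''(\Omega,E)$ for some $m\in Q$ have
measure at most $(3N)^de^{-s''}<|\cC|$. At any other point $x_*\in\cC$, Lemma
\ref{lem:paste}(1) gives $\|G_Q(x_*)\|\le e^{3t''}$. So Lemma \ref{lem:cartan}
applies with $B=-iP_X$ and
\[
J\log M\le C\lambda^{d/2}\ell^{0.7}t''\le CN^{2\alpha}\ell^{0.7}.
\]
Thus \eqref{eq:res} holds on a fraction at most
$C\exp(-cN^{\kappa/5-2\alpha})$ of $\cC$. Sum over $\cC$ and over the $N^C$
choices of $\ell$ and $Q$. Since $\kappa/5-2\alpha\ge6\alpha$, this proves (i).

(ii) We may take $n=0$, so that $x\notin\Sigma_N(\Omega,E)$. For each $m$, Lemma
\ref{lem:count}, applied to $\Sigma'$ and $x+\Omega m$, gives a radius
$r(m)\in[L_N,\sqrt N]$. Let $\Lambda^*$ be either $\Lambda$ or $\Lambda_N(0)$. Let
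$m\in\Lambda^*$ satisfy $\Lambda^*_{r(m)}(m)\subset[-N,N]^d$. Every $\ell$-box
$Q\subset\Lambda^*_{r(m)}(m)$ with $r(m)^{1/20}\le\ell\le r(m)$ satisfies
\eqref{eq:few}, and $\ell\ge N^\kappa$. So it violates \eqref{eq:res} for all $f$,
and $\|G_Q\|\le\exp(\ell^{0.9})$. By Lemma \ref{lem:sparse}, $m$ is
$(r(m),\gamma^*,\sqrt N)$-regular in $\Lambda^*$, where
\[
\gamma^*=\gamma(r')-C_d\frac{\log r'}{r'}\ge\frac12+\frac1{2\sqrt{r'}}
\]
because $r'\ge r_0$. For $\Lambda^*=\Lambda$, Lemma \ref{lem:paste}(2) shows that
$0$ is $(N,\gamma(N))$-good. For $\Lambda^*=\Lambda_N(0)$, Lemma
\ref{lem:paste}(1) gives $\|G_{\Lambda_N(0)}\|\le CN^de^{2\sqrt N}\le e^N$.
\end{proof}

For the rest of the paper $\lambda$ is fixed and $N$ is large. Let $\cF_N$ be the
family of the at most $N^C$ approximants in the definition of $\Sigma_N$, and put
\[
\eps=2\exp(-N^{0.9\kappa}),\qquad\eta=\exp(-N^{\alpha\kappa/3}).
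\]
By \eqref{eq:res},
\begin{equation}\label{eq:near}
x\in\Sigma_N(\Omega,E)\quad\Longrightarrow\quad
|f(\Omega,x)-E|\le\eps\ \text{ for some }f\in\cF_N .
\end{equation}
Moreover, for $\Omega\in\cO_\lambda$, $E\in I(\Omega)$, $f\in\cF_N$ and any test
cube $\cC$,
\begin{equation}\label{eq:wegner}
|\{x\in\cC:|f(\Omega,x)-E|\le\eps^{1/3}\}|\le\eta .
\end{equation}
To see this, apply Lemma \ref{lem:ind} at a scale $\tilde N$ within a factor $2$
of $N^{\kappa/2}$. Let $Q$ be the box of $f$. Outside a subset of $\cC$ of measure
$(3N)^d\exp(-\tilde N^\alpha)\le\eta$, all sites of $Q$ are regular at scale
$\tilde N$. There Lemma \ref{lem:paste}(1) gives
$\dist(E,\sigma(H_Q))\ge e^{-3\tilde N}>2\eps^{1/3}$.

Let $q\ge2$. We say that $(\Omega,x)$ has a \emph{double resonance at scale $N$}
if there are $E\in I(\Omega)$ and $n$ with $N^q\le|n|\le N^{3q}$ such that both
$x$ and $x+\Omega n$ lie in $\Sigma_N(\Omega,E)$.

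\begin{lemma}\label{lem:crit}
If $\Omega\in\cO_\lambda$ and $(\Omega,x)$ has double resonances at only finitely
many scales, then $H(\Omega,x)$ is localized in $I(\Omega)$.
\end{lemma}

\begin{proof}
For spectrally almost every $E$ there is a polynomially bounded solution $u\ne0$
of $Hu=Eu$ \cite[Section C.5]{Simon}. It suffices to show that every such $u$ with
$E\in I(\Omega)$ decays exponentially. Since $u$ is real analytic, it does not
vanish identically on the cell $0$. So for large $N$ the site $0$ is not
$(N,\frac12)$-good in $\Z^d$, and $x\in\Sigma_N(\Omega,E)$. Therefore all sites
with $N^q\le|m|\le N^{3q}$ are $(N,\frac12)$-good. Given a distant site $n$, choose
$N$ with $N^{2q}\le|n|<(2N)^{2q}$. Lemma \ref{lem:paste}(2), on the cube of radius
$\lfloor|n|/2\rfloor$ around $n$, gives $\|u\|_n\le e^{-|n|/5}$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:low} and \ref{thm:conf}}\label{subsec:pf12}
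Fix $x$. Let $T$ be the set of $(\Omega,v)$ such that
\[
|f(\Omega,x)-E|\le\eps\quad\text{and}\quad|\tilde f(\Omega,x+v)-E|\le\eps
\]
for some $E\in I(\Omega)$ and $f,\tilde f\in\cF_N$. It has complexity $N^C$. For
each $f$, fix one energy $E_f\in I(\Omega)$ within $\eps$ of $f(\Omega,x)$, if
there is one. Every $v\in T(\Omega)$ satisfies
$|\tilde f(\Omega,x+v)-E_f|\le3\eps$ for some $f$ and $\tilde f$. So
\eqref{eq:wegner} gives $|T(\Omega)|\le N^C\eta$ for $\Omega\in\cO_\lambda$.

By \eqref{eq:near}, a double resonance implies $\Omega n\in T(\Omega)$. By Lemma
\ref{lem:steep}, the $\Omega\in\cO_\lambda$ with a double resonance at scale $N$
have measure at most $N^{C-q}$. Take $q=C+1$. The Borel--Cantelli lemma and Lemma
\ref{lem:crit} finish the proof. \qed

\subsection{Proof of Theorem \ref{thm:twist}}\label{subsec:pf3}
(1) Put $\rho=2\eta$. We omit $\Omega$ from the arguments of $f\in\cF_N$. For
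$f,\tilde f\in\cF_N$ with $\dist(f(x),I_\lambda)\le\eps$, consider the shifts that
match a whole piece of the two graphs:
\[
Y_{f,\tilde f}=\{v\in[0,1)^2:\ |f(x+h)-\tilde f(x+v+h)|\le2\eps
\text{ for all }|h|\le\rho\}.
\]
Let $Y(\Omega,x)$ be the union of these sets. It has complexity $N^C$, jointly in
$(\Omega,x,v)$.

\emph{Step 1: for $\Omega\in\cO_\lambda$ and every $x$, the set $Y(\Omega,x)$ is
covered by $N^C$ discs of radius $\sqrt\eps$.} By (S2) it suffices to cover each
component of $Y_{f,\tilde f}$ by one disc. If this fails, the component contains
points $v$ and $v+w$ with $w$ of length $\sqrt\eps$. Put $z=x+v$. Comparing both
shifts with $f(x+jw)$ gives
\[
|\tilde f(z+(j+1)w)-\tilde f(z+jw)|\le4\eps\qquad
\text{for }0\le j\le\rho/\sqrt\eps .
\]
These increments add up to at most $8\sqrt\eps$. Also, $\tilde f$ is within
$e^{-N}$ of a $C\lambda$-Lipschitz function, and $\tilde f(z)$ is within $3\eps$
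of some $E\in I_\lambda$. Hence $|\tilde f-E|\le C\lambda\sqrt\eps\le\eps^{1/3}$ on
a segment of length $\rho>\eta$. This contradicts \eqref{eq:wegner}.

\emph{Step 2: for most $x$, a double resonance forces
$\Omega n\in Y(\Omega,x)$.} Fix $\Omega$ and $n$. If $x$ and $x+\Omega n$ lie in
$\Sigma_N(\Omega,E)$ with $E\in I_\lambda$, then \eqref{eq:near} gives $f$ and
$\tilde f$ with $\dist(f(x),I_\lambda)\le\eps$ and
\[
x\in U=\{x'\in[-1,2]^2:|f(x')-\tilde f(x'+\Omega n)|\le2\eps\}.
\]
If $\Omega n\notin Y(\Omega,x)$, then $x$ is within $\rho$ of $\partial U$. By
(S3), the $x$ for which this happens for some $f$, $\tilde f$ and $|n|\le N^{3q}$
have measure at most $N^{C+6q}\rho$.

\emph{Step 3: for each $x$, few angles have $\Omega n\in Y(\Omega,x)$.} Use the
parameter $p=\tan((\theta-\theta_0)/2)\in[-1,1]$, where $\theta_0\in\{0,\pi\}$.
Then $\Omega$ is a rational function of $p$ of bounded degree. For each $p$ and
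each $|n|\ge N^q$, some coordinate $k\in\{1,2\}$ satisfies
\begin{equation}\label{eq:fast}
|\partial_p(\Omega n)_k|\ge2c_2N^q,
\end{equation}
where $c_2>0$ depends only on $A_1$ and $A_2$. Apply (S4) to the planar sets
$\{(p,v_k):v\in Y(\Omega,x)\}$. This gives $N^C$ monotone functions $g$ with
values in $[0,1]$. By Step 1, the sections over angles in $\Theta$ have measure at
most $\eps'=N^C\sqrt\eps$. So, apart from finitely many $p$, each point of such a
section is within $\eps'$ of some $g(p)$.

Discard the $p$ with $|g'(p)|>c_2N^q$ for some $g$. Since $\int|g'|\le1$, they have
measure at most $N^{C-q}$. Now fix $k$, $g$, $n$ and an integer $j$. The set where
\eqref{eq:fast} holds and $|g'|\le c_2N^q$ consists of $N^C$ intervals. On each of
them $(\Omega n)_k-j-g$ has derivative at least $1$ in absolute value, so it lies
in $[-\eps',\eps']$ on a set of length at most $2\eps'$. Sum over $k$, $g$,
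$|n|\le N^{3q}$ and $|j|\le CN^{3q}$. The angles in $\Theta$ with
$\Omega n\in Y(\Omega,x)$ for some $N^q\le|n|\le N^{3q}$ thus have measure at most
$N^{C-q}+N^{C+9q}\sqrt\eps$.

Take $q=C+2$. By Steps 2 and 3 and Fubini's theorem, the pairs
$(\theta,x)\in\Theta\times\T^2$ with a double resonance at scale $N$ have measure
at most $1/N$. This is summable over powers of $2$, so Lemma \ref{lem:crit} proves
(1).

(2) By translation we may assume that $\psi$ is supported in the cell $0$. Let
$E\in I_\lambda$. Apply Lemma \ref{lem:count} to $\Sigma_N$ with
$L=N^{C_1\nu+10}$; its proof gives $r=\lceil L\rceil$. At most $r^{0.7}$ sites of
$[-r,r]^2$ have their configuration in $\Sigma_N(\Omega,E)$. Since
$r^{0.3}\ge N^3$, there is an integer $R\in[r/2,r-N^2]$ such that all sites with
$\bigl||m|-R\bigr|\le N^2$ are $(N,\frac12,N)$-regular in $\Lambda=\Z^2$.

Let $\chi_0$ be the indicator function of the cell $0$, and $\chi_N$ that of the
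cells with $|m|>2r$. Let $z=E+i\zeta$ with $0<|\zeta|\le e^{-2N}$, and let
$u=(H-z)^{-1}\chi_Nh$ with $\|h\|=1$. Near the regular sites just found we have
$(H-E)u=i\zeta u$. So \eqref{eq:inhom} gives
$\|u\|_m\le2e^{-N/2}\|u\|_{\Lambda_N(m)}$ there. Iterating $N-1$ times yields
$\|u\|_m\le e^{-N^2/3}/|\zeta|$ for $|m|=R$. By \eqref{eq:shell},
\[
\|\chi_0(H-z)^{-1}\chi_N\|\le\zeta^{-2}e^{-N^2/4}.
\]

The function $\phi(E)=e^{itE}\overline{g(E)}$ has an almost analytic extension
supported in $\{E\in I_\lambda,\ |\zeta|\le e^{-2N}\}$ whose
$\bar\partial$-derivative is at most $C'(|t|+e^{2N})^3\zeta^2$. One obtains it by
cutting off the second-order Taylor polynomial in $i\zeta$. The
Helffer--Sj\"ostrand formula gives
\[
\|\chi_Ne^{-itH}g(H)\chi_0\|=\|\chi_0\phi(H)\chi_N\|
\le C'(|t|+e^{2N})^3e^{-N^2/4}.
\]
For large $N\ge\log|t|$ this is at most $e^{-N}$. Since $r\le N^C$, summing over
these $N$ proves (2). \qed

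\section{Conclusion}
The description of an incommensurate system by its local configurations determines
more than averaged quantities such as the density of states. Once it is made
quantitative for thin sets of configurations, it yields Anderson localization for
continuum operators in every dimension, and for twisted bilayers at almost every
angle.

Some questions remain. At a prescribed angle, such as $\pi/4$, we have bounded the
transport but have not proved that the spectrum is pure point. We do not know when
the exceptional energies in Theorem \ref{thm:conf} can be removed. The spectrum
between the classical threshold and the absolutely continuous half-line is not
determined here.

\end{document}
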